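\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\bd}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\title[Sampling colorings with $\Delta+1$ colors]{Sampling Colorings with $\Delta+1$ Colors:\\ Glauber Dynamics on the Unfrozen Colorings}
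\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jain, Mizgerd and Vigoda proved rapid mixing of the Glauber dynamics for $k$-colorings when $k\ge(1+\delta)\Delta$, on graphs of girth at least $7$ and large maximum degree $\Delta$. Mizgerd has since reached $k\ge\Delta+2$ on all graphs. With $\Delta+1$ colors the chain can have frozen states. For connected graphs with $\Delta\ge3$, the remaining colorings are known to form one communicating class.

We prove that the dynamics mixes rapidly on this class. For every fixed $\Delta\ge3$ and every connected $n$-vertex graph of maximum degree $\Delta$ other than $K_{\Delta+1}$, the relaxation time is $O(n)$ and the mixing time is $O(n^2)$. Both orders are optimal, and the number of colors cannot be lowered, even for graphs of large girth. The implied constants are $\Delta^{O(\log\Delta)}$ in general. For triangle-free graphs they are $\Delta^{O(1)}$, which gives polynomial mixing with $\Delta+1$ colors even when the degree grows with $n$.
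\end{abstract}

\maketitle

\section{Introduction}

How many colors does the single-site Markov chain need in order to sample a proper coloring efficiently? Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$, and let $\Omega$ be the set of its proper colorings with colors from $[k]=\{1,\dots,k\}$. We study the following chain.

\begin{definition}[Metropolis Glauber dynamics]
From $\sigma\in\Omega$, pick $(v,c)\in V\times[k]$ uniformly at random. If no neighbor of $v$ has color $c$, give $v$ the color $c$. Otherwise stay at $\sigma$.
\end{definition}

The mixing time $\Tmix$ is the number of steps needed, from the worst starting state, to come within total variation distance $1/4$ of stationarity. The relaxation time $\Trel$ is the reciprocal of the spectral gap.

Jerrum~\cite{Jer} proved rapid mixing for $k>2\Delta$. Vigoda~\cite{Vig} lowered the ratio to $11/6$, and Carlson and Vigoda~\cite{CV} to $1.809$. Building on a coupling of Hayes and Vigoda~\cite{HV}, Jain, Mizgerd and Vigoda~\cite{JMV} proved $\Tmix=O_\delta(n\log n)$ for $k\ge(1+\delta)\Delta$, provided that the girth is at least $7$ and $\Delta\ge\Delta_0(\delta)$. Chen and Liu~\cite{CL} then treated girth $5$. For general graphs of large degree, Yang~\cite{Yang} reached the ratio $1+1/e$, and Boban et al.~\cite{BCF} obtained $O_\delta(n\log n)$ mixing for $k\ge(1+\delta)\Delta$. Finally, Mizgerd~\cite{Miz} proved Jerrum's conjecture by showing that $\Trel\le Cn\Delta^C$ for every graph and every $k\ge\Delta+2$. Both \cite{BCF} and \cite{Miz} report an independent proof of the conjecture by Shao and Shi.

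These results stop at $\Delta+2$, below which the chain can be reducible. Call a vertex \emph{frozen} in $\sigma$ if all $k$ colors appear on its closed neighborhood. Call $\sigma$ frozen if all of its vertices are. We write $\Omega^+$ for the set of unfrozen colorings, so that $\Omega^+=\Omega$ when $k\ge\Delta+2$.

Suppose that $k=\Delta+1\ge4$ and that $G$ is connected and not complete. Feghali, Johnson and Paulusma~\cite{FJP} proved that the dynamics is irreducible on $\Omega^+$, where its stationary distribution is uniform. For fixed $\Delta$, this class has diameter $O(n)$, by Bousquet, Feuilloley, Heinrich and Rabie~\cite{BFHR}. Bonamy, Bousquet and Perarnau~\cite{BBP} showed that it contains all but an exponentially small fraction of $\Omega$, and that the mixing time on it can be at least of order $n^2$. To our knowledge, no polynomial upper bound was known, even for $\Delta=3$. Our main result matches their lower bound.

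\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a connected graph with $n$ vertices and maximum degree $\Delta$, let $k\ge\max\{\Delta+1,4\}$, and suppose that $G\ne K_k$. Then the Glauber dynamics on $\Omega^+$ satisfies
\[
\Trel\le k^{C\log k}\,n\qquad\text{and}\qquad \Tmix\le k^{C\log k}\,n^2 .
\]
If $G$ is triangle-free, then
\[
\Trel\le k^{C}n\qquad\text{and}\qquad \Tmix\le k^{C}n^2 .
\]
\end{theorem}

The new case is $k=\Delta+1$. The same bounds hold for the heat-bath dynamics, which makes every move with at least the Metropolis probability. Neither the dependence on $n$ nor the range of $k$ can be improved by assuming large girth.

\begin{proposition}\label{prop:sharp}
Under the hypotheses of Theorem~\ref{thm:main}, $\Trel\ge n$. Moreover, for all $\Delta,g\ge3$ there is $c>0$ such that each of the following holds for infinitely many connected graphs of maximum degree $\Delta$ and girth at least $g$.
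\begin{enumerate}
\item With $k=\Delta+1$, the dynamics on $\Omega^+$ has $\Tmix\ge cn^2$.
\item With $k=\Delta$, every communicating class contains at most an $e^{-cn}$ fraction of $\Omega$.
\end{enumerate}
\end{proposition}

In particular, the order $n\log n$ in \cite{JMV} does not extend to $\Delta+1$ colors. The assumption $k\ge4$ is also needed, since the winding number splits the unfrozen $3$-colorings of a long cycle into several classes.

\begin{remark}
One would like the bound $k^Cn$ for all graphs, and we do not prove this. For graphs with triangles, Theorem~\ref{thm:main} gives polynomial mixing at $k=\Delta+1$ when $\Delta\le\exp(O(\sqrt{\log n}))$, and quasipolynomial mixing beyond that. The only superpolynomial loss occurs in Lemma~\ref{lem:treepaths}.
\end{remark}

\subsection{Technical Overview}

With $\Delta+2$ colors, any vertex can be moved out of the way in one step, so local changes can be carried out locally. With $\Delta+1$ colors, a coloring in $\Omega^+$ may be frozen everywhere except at a few vertices. Changing a given vertex may then require moves arbitrarily far from it. We separate this obstruction from the rest of the problem by means of an intermediate chain.

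A \emph{recoloring} is a move between proper colorings that changes one vertex. A \emph{swap} is a move between proper colorings that exchanges the colors at the ends of an edge. For a set $R$ of ordered pairs of colorings, let
\[
\cE_R(f)=\frac1{|\Omega|}\sum_{(\sigma,\sigma')\in R}\bigl(f(\sigma)-f(\sigma')\bigr)^2 .
\]
We write $\cE_1$ when $R$ consists of the recolorings, and $\cE_2$ when it consists of the recolorings and the swaps. Variances are taken under the uniform distribution on all of $\Omega$.

\medskip
\noindent\textbf{Stage I: The swap dynamics.}
Once swaps are allowed, no coloring is stuck, and we prove a Poincar\'e inequality.

\begin{theorem}\label{thm:swap}
Under the hypotheses of Theorem~\ref{thm:main}, every $f:\Omega\to\mathbb R$ satisfies $\Var f\le k^{O(\log k)}\cE_2(f)$. If $G$ is triangle-free, then $\Var f\le k^{O(1)}\cE_2(f)$.
\end{theorem}

The starting point is Mizgerd's three-color inequality, which bounds the variance by the effect of flipping two-colored trees. A vertex of such a tree that is not a leaf has two neighbors of the same color, so it is unfrozen. This lets us flip a tree by recolorings and swaps, at quasipolynomial cost. For triangle-free graphs we show that, under suitable weights, large trees can be ignored.

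\medskip
\noindent\textbf{Stage II: Removing the swaps.}
The second stage costs a polynomial factor on every graph.

\begin{theorem}\label{thm:reduction}
Under the hypotheses of Theorem~\ref{thm:main}, suppose that $\tau\ge1$ and that $\Var f\le\tau\cE_2(f)$ for all $f:\Omega\to\mathbb R$. Then the Glauber dynamics on $\Omega^+$ has $\Trel\le k^{O(1)}\tau n$.
\end{theorem}

Here a comparison of $\cE_2$ with $\cE_1$ cannot work. For the indicator of an almost frozen coloring, their ratio can be of order $n$. Instead we bound the variance by a few terms, each of which resamples a whole net of small, separated blocks at once. Given the colors outside the net, the blocks are independent, and each contains an unfrozen vertex with probability at least $k^{-4}$. An unfrozen vertex in one block allows the Glauber dynamics to change the blocks near it. What remains is a kinetically constrained chain on a product space.

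\subsection{Comparison with previous work}

We use two recent results without proof. They are the recoloring theorem of Cambie, Cames van Batenburg, Cranston, van den Heuvel and Kang (Theorem~\ref{thm:lists}) and Mizgerd's three-color inequality (Theorem~\ref{thm:three}).

\medskip
\noindent\textbf{Tree dynamics.}
The closest earlier work is \cite{Miz}. The computation in Lemma~\ref{lem:treegap} is Mizgerd's, and Lemma~\ref{lem:treepaths} is the analogue of his quasipolynomial comparison for $\Delta+2$ colors. The plan of Section~\ref{sec:trianglefree} is also his: random lifetimes bound the fluctuations of the boundary colors of a tree from above, and independent color switches bound them from below. We give complete proofs of the versions that we need.

\medskip
\noindent\textbf{Local uniformity.}
The usual lower bound on the number of available colors, due to Dyer and Frieze~\cite{DF}, resamples the neighbors of a vertex. It says nothing when those neighbors cannot move. Lemma~\ref{lem:avail} combines it with a count of two-vertex moves that covers this case.

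\medskip
\noindent\textbf{Frozen regions.}
Stage II has no counterpart when $k\ge\Delta+2$. It uses the detectability lemma~\cite{AALV}, with the proof of Anshu, Arad and Vidick~\cite{AAV}. The constrained chain is a variant of those in \cite{CMRT,HMT}, and the martingale step in its analysis follows Martinelli and Toninelli~\cite{MT}. The example in Proposition~\ref{prop:sharp}(1) adapts that of \cite{BBP}.

\subsection{Notation}

Until Section~\ref{sec:final}, $G$ and $k$ satisfy the hypotheses of Theorem~\ref{thm:main}, and $n\ge2$ (the case $n=1$ is trivial). All degrees are at most $k-1$, so a frozen vertex sees every color other than its own exactly once. Norms and inner products on a finite set refer to the uniform probability measure. For $T\subseteq V$, we write $\partial T$ for the set of edges with exactly one end in $T$. The symbol $\avg$ denotes a uniform average, and $x_\pm=\max\{\pm x,0\}$. Implied constants are absolute unless a subscript indicates otherwise. Since $k\ge4$, constant factors can be absorbed into $k^{O(1)}$.

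\subsection{Outline of Paper}

Section~\ref{sec:local} treats changes on sets of bounded size. Sections~\ref{sec:swap} and~\ref{sec:trianglefree} prove the two parts of Theorem~\ref{thm:swap}, with one computation deferred to Appendix~\ref{app}. Section~\ref{sec:remove} proves Theorem~\ref{thm:reduction}, and Section~\ref{sec:final} concludes. A reader interested only in bounded degree can skip Section~\ref{sec:trianglefree} and the appendix.

\section{Local Recoloring Sequences}\label{sec:local}

We use the following list version of the theorem of \cite{FJP}.

\begin{theorem}[\cite{CCCHK}]\label{thm:lists}
Let $H$ be a connected graph of maximum degree at least $3$, with lists satisfying $|L(v)|\ge\deg_H(v)+1$ for all $v$. Take two proper $L$-colorings, in each of which some vertex can be recolored. Then one can be transformed into the other by recolorings.
\end{theorem}

\begin{lemma}\label{lem:connect}
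Suppose that $\sigma,\sigma'\in\Omega$ agree outside $B\subseteq V$.
\begin{enumerate}
\item They are joined by recolorings and swaps inside $B$.
\item Suppose also that $B$ is connected and contains an unfrozen vertex of $\sigma$ and an unfrozen vertex of $\sigma'$. Then they are joined by recolorings inside a connected set $B'\supseteq B$ with $|B'|\le|B|+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ have current color $a$ and target color $c=\sigma'(v)\ne a$. We give $v$ the color $c$ while changing only $v$ and its neighbors of color $c$. None of these vertices has its target color, so they lie in $B$, and the set of disagreements shrinks.

First recolor the unfrozen neighbors of color $c$, and let $W$ be the set of frozen ones. For each $w\in W$, the only neighbor of color $a$ is $v$. If $W$ is empty, recolor $v$. If $|W|=1$, use a swap. If $|W|\ge2$, then $v$ is unfrozen. Move $v$ to a third color, give every vertex of $W$ the color $a$, and then give $v$ the color $c$.

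(2) For any $B'\supseteq B$, the lists $L(v)=[k]\setminus\sigma(N(v)\setminus B')$ satisfy $|L(v)|\ge\deg_{G[B']}(v)+1$. Pick $z\in B$. If $\deg_G(z)\ge3$, add three neighbors of $z$ to $B$ and apply Theorem~\ref{thm:lists}.

Otherwise take $B'=B$. As $k\ge4$, we have $|L(z)|\ge\deg_{G[B]}(z)+2$. We claim that if all lists have size at least $\deg+1$, and every component has a vertex whose list has size at least $\deg+2$, then recolorings connect all list colorings. Deleting such a vertex $z$ preserves the hypothesis, so by induction there is a recoloring sequence for the remaining graph. Before any step that would conflict with $z$, move $z$ to another color absent from its neighbors. At the end, give $z$ its target color.
\end{proof}

Let $R_b$ be the set of pairs of colorings that agree outside some connected set of at most $b$ vertices. Let $R_b^+$ consist of the pairs for which this set can be chosen to contain an unfrozen vertex of each coloring.

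\begin{corollary}\label{cor:route}
We have $\cE_{R_b}\le k^{O(b)}\cE_2$ and $\cE_{R_b^+}\le k^{O(b)}\cE_1$.
\end{corollary}

\begin{proof}
Join each pair by a simple path from Lemma~\ref{lem:connect}. Its length is at most $k^{b+3}$. A pair whose path uses a given move agrees with that move outside a connected set of at most $b+3$ vertices containing the changed vertices. There are $k^{O(b)}$ such sets, and hence $k^{O(b)}$ such pairs. Now apply Cauchy--Schwarz along each path.
\end{proof}

\section{Spectral Gap of the Swap Dynamics}\label{sec:swap}

\subsection{The three-color inequality}

Let $\alpha$ be a pair of colors. The \emph{$\alpha$-pattern} $\eta$ of a coloring is obtained by replacing both colors of $\alpha$ by a symbol $*$. We regard $\alpha$ as part of the data of $\eta$, so a sum over $\eta$ includes a sum over $\alpha$. The \emph{components} of $\eta$ are those of the subgraph induced by $X=\eta^{-1}(*)$. Each has two proper $\alpha$-colorings, which we label by signs. To \emph{flip} a component is to change its sign. The colorings with pattern $\eta$ thus form a discrete cube, the \emph{fiber} of $\eta$.

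For a set $S$ of components, let $\chi_{\eta,S}$ equal the product of their signs on this fiber, and zero elsewhere. For each fixed $\alpha$, these functions form an orthogonal basis. Given $f$, put
\[
F(\eta,S)=\frac{|\langle f,\chi_{\eta,S}\rangle|}{\|\chi_{\eta,S}\|}.
\]
A \emph{tree} is a component that induces a tree. We fix an order on vertex sets and use it to break all ties. The next statement uses this notation for the $3$-colorings of a graph $H$.

\begin{theorem}[{Mizgerd \cite[Observation 2.3 and Proposition 2.4]{Miz}}]\label{thm:three}
Let $H$ be a $3$-colorable graph with positive vertex masses and an arbitrary set of marked vertices. Write $m(T)$ for the total mass of $T$. If $S$ contains a tree with no marked vertex, let $T_S$ be such a tree of least mass. Let $L_\alpha$ be the operator that multiplies $\chi_{\eta,S}$ by $1/m(T_S)$ for these $S$, and by $0$ for all other $S$, where $\eta$ ranges over $\alpha$-patterns. Then every function $f$ on the proper $3$-colorings of $H$ satisfies
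\[
\Bigl\|\sum_\alpha L_\alpha f\Bigr\|^2\ \ge\ \sum_{\eta,S}\frac{|T_S|+2-|\partial T_S|}{2\,m(T_S)^2}\,F(\eta,S)^2 ,
\]
where the sum is over those $S$ for which $T_S$ exists.
\end{theorem}

In \cite{Miz}, ties are broken so as to maximize the right side, so any other rule is also valid.

We apply the theorem to $G$ by fixing a triple $\Gamma$ of colors and conditioning on $H=G[\sigma^{-1}(\Gamma)]$ and on the colors outside $H$. If $\Gamma=\alpha\cup\{c\}$, then the boundary in $H$ of a tree $T$ is the set $\partial_cT$ of edges from $T$ to vertices of color $c$. Since $T$ spans $|T|-1$ edges,
\begin{equation}\label{eq:boundary}
\sum_{c\notin\alpha}|\partial_cT|=|\partial T|\le(k-3)|T|+2 .
\end{equation}

\begin{lemma}\label{lem:treegap}
We have $\Var f\le4\sum F(\eta,S)^2$, where the sum is over the pairs $(\eta,S)$ such that $S$ contains a tree with at most $2k^2$ vertices.
\end{lemma}

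\begin{proof}
Define $L_\alpha$ on $G$ with unit masses and no marks. Put $L=\sum_\alpha L_\alpha$ and $L_\Gamma=\sum_{\alpha\subset\Gamma}L_\alpha$. The operators of disjoint pairs commute and are positive semidefinite, so their cross terms are nonnegative. Each pair lies in $k-2$ triples. Writing $t=|T_S|$, Theorem~\ref{thm:three} and \eqref{eq:boundary} give
\begin{align*}
\|Lf\|^2&\ge\sum_\Gamma\|L_\Gamma f\|^2-(k-3)\sum_\alpha\|L_\alpha f\|^2\\
&\ge\sum_{\eta,S}\Bigl(\frac{(k-2)(t+2)-|\partial T_S|}2-(k-3)\Bigr)\frac{F(\eta,S)^2}{t^2}
\ \ge\ \sum_{\eta,S}\frac{F(\eta,S)^2}{2t}=\frac12\langle f,Lf\rangle .
\end{align*}
A function in the kernel of $L$ is invariant under all tree flips. These include all recolorings and swaps, so the function is constant by Lemma~\ref{lem:connect}(1). Hence $\Var f\le2\sum F(\eta,S)^2/|T_S|$. By Parseval, the terms with $|T_S|>2k^2$ contribute at most $k^{-2}\binom k2\Var f\le\frac12\Var f$.
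\end{proof}

\subsection{Flipping a tree}

Let
\[
\mc N_j=\sum_{\eta,S}\#\{\text{trees in $S$ with $j$ vertices}\}\,F(\eta,S)^2
=\frac1{4|\Omega|}\sum_{\sigma,\alpha,T}\bigl(f(\sigma)-f(\sigma^T)\bigr)^2 .
\]
In the last sum, $T$ is a tree with $j$ vertices in the $\alpha$-pattern of $\sigma$, and $\sigma^T$ is obtained by flipping it.

\begin{lemma}\label{lem:treepaths}
For every $j\ge1$, we have $\mc N_j\le(kj)^{O(\log 2j)}\cE_2(f)$.
\end{lemma}

\begin{proof}
A tree with at most two vertices is flipped by one recoloring or swap. In a larger tree $T$, choose $v$ so that each component of $T-v$ has at most $|T|/2$ vertices. Then $v$ has two neighbors in $T$, and they have the same color. So $v$ can be \emph{parked} at a color outside $\alpha$. Flip the components of $T-v$ recursively, and then give $v$ its flipped color. This takes at most $2j$ moves, and at most $1+\log_2j$ vertices are parked at any time.

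Fix $\alpha$ and a move. Let $\rho$ be the coloring before the move, and let $v_0$ be a vertex that it changes. If the path for $(\sigma,\alpha,T)$ uses this move, then $T$ is the component of $v_0$ in the subgraph induced by $\rho^{-1}(\alpha)$ and the parked vertices. We can recover $T$ by starting from the component of $v_0$ in $\rho^{-1}(\alpha)\cup\{v_0\}$ and repeatedly adding a parked vertex adjacent to the current component. Each step has at most $kj$ options, including that of stopping. So there are at most $(kj)^{2+\log_2j}$ choices for $T$, and then two for $\sigma$. Cauchy--Schwarz along the paths completes the proof.
\end{proof}

Lemmas~\ref{lem:treegap} and~\ref{lem:treepaths} give $\Var f\le4\sum_{j\le2k^2}\mc N_j\le k^{O(\log k)}\cE_2(f)$. This is the first part of Theorem~\ref{thm:swap}.

\section{Local Uniformity on Triangle-Free Graphs}\label{sec:trianglefree}

In this section $G$ is triangle-free. By the first part of Theorem~\ref{thm:swap}, we may assume that $k\ge1000$. Fix $f$ and a parameter $p\ge2$, which will be a large absolute constant. We write $\Err$ for any nonnegative quantity bounded by $k^{O_p(1)}\cE_2(f)$.

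For a tree $T$ of an $\alpha$-pattern $\eta$ and a color $c\notin\alpha$, define
\[
\delta_c(T)=|T|+1-|\partial_cT|,\qquad
\varphi(\eta,T)=\min\Bigl\{1,\ |T|^{-1/2}\avg_{c\notin\alpha}\delta_c(T)_+\Bigr\}.
\]
By \eqref{eq:boundary},
\begin{equation}\label{eq:meandeficit}
\avg_{c\notin\alpha}\delta_c(T)\ge0 .
\end{equation}

We next assign weights to the trees in a set $S$ of components. Give each tree $T\in S$ an independent exponential variable $E_T$ of mean $1$, and set
\[
m_T=4|T|-1,\qquad z_T=(E_T/m_T)^p .
\]
For $t>0$, let $T(t)$ be the tree in $S$ that maximizes $z_T$ subject to $m_T\le t$, if there is one. Define
\[
\omega(S,T)=\E\int_0^\infty\one\{T(t)=T\}\min\{z_T,k^p\}\,\frac{dt}{t^3}.
\]
These weights have three properties that we will use.
\begin{itemize}
\item[(W1)] $\sum_T\omega(S,T)\le k^p$.
\item[(W2)] If $S$ contains a tree $T_0$ with at most $2k^2$ vertices, then $\sum_T\omega(S,T)\ge k^{-O(p)}$.
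\item[(W3)] $\omega(S,T)$ does not decrease when a tree of $S$ other than $T$ gains a vertex.
\end{itemize}
The first holds because $m_T\ge3$. For the second, restrict to $E_{T_0}\ge1$ and $t\ge m_{T_0}$. For the third, the enlarged tree has a larger value of $m$ and a smaller value of $z$.

For a function $g(\eta,T)$, put
\[
\wt g=\sum_{\eta,S}\ \sum_{\text{trees }T\in S}\omega(S,T)\,F(\eta,S)^2\,g(\eta,T).
\]
We bound $\wt\varphi$ from both sides.

\begin{proposition}\label{prop:upper}
We have $\wt\varphi\le408\,p^{-1/2}\wt1+\Err$.
\end{proposition}

\begin{proposition}\label{prop:lower}
There is an absolute constant $C_0$, independent of $p$, such that $\wt1\le C_0\wt\varphi+\Err$.
\end{proposition}

Choose $p$ so that $408\,C_0p^{-1/2}\le1/2$. The two propositions then give $\wt1\le k^{O(1)}\cE_2(f)$. By (W2) and Lemma~\ref{lem:treegap}, $\Var f\le k^{O(1)}\wt1$. This proves the second part of Theorem~\ref{thm:swap}.

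\subsection{The upper bound}

We need a deterministic inequality. Take a finite ordered set of indices $i$, with real numbers $m_i$ and $\delta_i$ and positive numbers $E_i$. For $s\in[0,1]$, put
\[
m_i(s)=m_i-s\delta_i,\qquad z_i(s)=\bigl(E_i/m_i(s)\bigr)^p .
\]
Assume that all $m_i(s)$ are positive. For $0<u<\max_iz_i(s)$, let $i(s,u)$ be the first index that minimizes $m_i(s)$ subject to $z_i(s)>u$. Integrating over these $u$, define
\[
\Psi(s)=\int\frac{du}{m_{i(s,u)}(s)^2},\qquad D(s)=\int\frac{\delta_{i(s,u)}\,du}{m_{i(s,u)}(s)^2}.
\]
Let $M_s(t)=\max\{z_i(s):m_i(s)\le t\}$, where an empty maximum is $0$. By Fubini's theorem,
\begin{equation}\label{eq:fubini}
\Psi(s)=2\int_0^\infty M_s(t)\,\frac{dt}{t^3}.
\end{equation}

\begin{lemma}\label{lem:life}
Suppose that the $z_i(0)$ are distinct and that $m_i(s)\ge100(p+2)$ for all $i$ and $s$. For $t\ge\min_im_i$, let $j(t)$ be the index that attains $M_0(t)$. Then
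\[
\sqrt p\int M_0(t)\,\frac{(\delta_{j(t)})_+}{\sqrt{m_{j(t)}}}\,\frac{dt}{t^3}\ \le\ 10\bigl(D(1)-D(0)-5\Psi(1)\bigr)+102\,\Psi(0).
\]
\end{lemma}

The proof is in Appendix~\ref{app}.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Given $(\eta,S)$ and $c\notin\alpha$, take the trees of $S$ as indices, with data $m_T$, $\delta_c(T)$ and $E_T$. Call the resulting functions $\Psi_c$ and $D_c$. Note that
\[
m_T(1)=3|T|-2+|\partial_cT|=\sum_{v\in T}(1+\deg_Hv),
\]
where $H$ is the subgraph on the colors $\alpha\cup\{c\}$. In particular, $m_T(s)\ge|T|$ for all $s$.

Apply Theorem~\ref{thm:three} with vertex masses $1+\deg_Hv$. Its left side is at most $3\sum_\alpha\|L_\alpha f\|^2$. So for any choice of marks,
\[
\sum_{\eta,S}\frac{\delta_c(T_S)-5}{m(T_S)^2}\,F(\eta,S)^2\le0,
\]
where the sum is over patterns of $H$ and $c$ is the third color. Give each vertex of $H$ an independent exponential lifetime whose rate is its mass. Mark the vertices with lifetime at most $u^{1/p}$. The least lifetimes in the disjoint trees $T\in S$ are jointly distributed as the variables $E_T/m_T(1)$. Now integrate over $u>0$, take expectations, average over the conditioning, and sum over all triples. This gives
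\begin{equation}\label{eq:marks}
\sum_{\eta,S}F(\eta,S)^2\,\avg_c\E\bigl[D_c(1)-5\Psi_c(1)\bigr]\le0 .
\end{equation}

Call $S$ \emph{small} if it contains a tree with fewer than $100(p+2)$ vertices. Put $z_T^*=(E_T/|T|)^p$, which bounds $z_T(s)$ for every $s$. By memorylessness, $\E(z_T^*-k^p)_+\le O_p(k^p)\,e^{-k|T|}$. Lemma~\ref{lem:treepaths} shows that $\sum_{j<100(p+2)}\mc N_j$ and $\sum_je^{-kj}\mc N_j$ are both at most $\Err$. Therefore
\begin{equation}\label{eq:errors}
\sum_{\eta,\ S\text{ small}}F(\eta,S)^2\le\Err,\qquad
\sum_{\eta,S}F(\eta,S)^2\sum_{\text{trees }T\in S}\E(z_T^*-k^p)_+\le\Err .
\end{equation}

We draw three conclusions. First, $\delta_c(T)\ge-m_T(1)$, and so
\[
D_c(1)-5\Psi_c(1)\ge-6\max_Tz_T^*\ge-6k^p-6\sum_T(z_T^*-k^p)_+ .
\]
Hence the part of the sum \eqref{eq:marks} over sets that are not small is at most $\Err$. Second, the tree selected at $s=0$ does not depend on $c$, so $\avg_cD_c(0)\ge0$ by \eqref{eq:meandeficit}. Third, \eqref{eq:fubini} and \eqref{eq:errors} give
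\[
\sum_{\eta,S}F(\eta,S)^2\avg_c\E\Psi_c(0)\le2\wt1+\Err .
\]

Lemma~\ref{lem:life} applies almost surely whenever $S$ is not small. Summing it, we obtain
\[
\sqrt p\sum_{\eta,\ S\text{ not small}}F(\eta,S)^2\sum_T\omega(S,T)\,\frac{\avg_c\delta_c(T)_+}{\sqrt{m_T}}\le204\wt1+\Err .
\]
Finally, $m_T\le4|T|$, and small sets contribute at most $\Err$ to $\wt\varphi$ by (W1) and \eqref{eq:errors}.
\end{proof}

\subsection{Stability of the weights}

Let $\eta$ and $\eta'$ be patterns for the same pair $\alpha$, with starred sets $X$ and $X'$. Write $\eta\to\eta'$ if they agree outside the ends of some edge, and either $X'=X$, or $X'=X\cup\{y\}$ for a vertex $y$ with at most one neighbor in $X$. Distinct components of $\eta$ then lie in distinct components of $\eta'$. So each set $S$ of components of $\eta$ determines a set $S'$ of components of $\eta'$. This map is injective, and a component is a tree exactly when its image is.

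\begin{lemma}\label{lem:stable}
We have $\sum_{\eta\to\eta'}\sum_S\bigl(F(\eta,S)-F(\eta',S')\bigr)_+^2\le k^{O(1)}\cE_2(f)$.
\end{lemma}

\begin{proof}
For $\sigma'$ in the fiber of $\eta'$, let $\sigma$ be the coloring in the fiber of $\eta$ that agrees with $\sigma'$ on $X$. Set $h(\sigma')=f(\sigma)$. The map $\sigma'\mapsto\sigma$ is onto and $r$-to-one with $r\in\{1,2\}$, and it pulls $\chi_{\eta,S}$ back to $\pm\chi_{\eta',S'}$. So the projection of $h$ onto $\chi_{\eta',S'}$ has norm $\sqrt r\,F(\eta,S)\ge F(\eta,S)$. By the triangle inequality and Bessel's inequality, the sum over $S$ is at most $|\Omega|^{-1}\sum_{\sigma'}(f(\sigma)-f(\sigma'))^2$. Each pair $(\sigma,\sigma')$ lies in $R_2$ and occurs at most once for each $\alpha$. Apply Corollary~\ref{cor:route}.
\end{proof}

We will also resample many vertices at once. For each choice of $\alpha$, $X$ and $T$, suppose that we are given a nonempty finite family of pairs $(\mc P,g)$. Here $\mc P$ partitions the $\alpha$-patterns with starred set $X$ into product sets, meaning that within a class the vertices choose their colors independently from fixed lists. The function $g$ maps these patterns to $[0,1]$. Let $\bar g$ be its average over the classes of $\mc P$.

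\begin{corollary}\label{cor:resample}
With averages taken over the given families, $\wt{\avg\bar g}\le4\wt{\avg g}+\Err$.
\end{corollary}

\begin{proof}
Fix $S$ and a class, and let $\bar F$ be the mean of $F=F(\cdot,S)$ on the class. Use the inequalities $F^2\le2\bar F^2+2(F-\bar F)^2$ and $\bar F^2\le2F^2+2(F-\bar F)^2$. Summing over the class gives
\[
\sum F^2\bar g\le4\sum F^2g+6\sum(F-\bar F)^2 .
\]
By the Efron--Stein inequality, the last sum is at most $\sum(F(\eta,S)-F(\eta',S))_+^2$, taken over ordered pairs in the class that differ at one vertex. Multiply by $\omega(S,T)$, average over the family, and sum. The error is bounded by (W1) and Lemma~\ref{lem:stable}.
\end{proof}

\subsection{Lower bound on the number of available colors}

For a pattern $\eta$ and $v\notin X$, let $A(v)$ be the set of colors outside $\alpha$ that do not appear on the closed neighborhood of $v$. Put $a(v)=|A(v)|$. Call a tree $T$ \emph{wide} if $|\partial T|>(k-2)|T|/2$. For a function $g(\eta,T,w)$, write
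\[
\bd g=\Bigl\langle\one\{T\text{ wide}\}\avg_{uw\in\partial T}g(\eta,T,w)\Bigr\rangle ,
\]
where $u$ is the end of the edge in $T$. The other end $w$ lies outside $X$.

\begin{lemma}\label{lem:avail}
We have $k\bd1\le600\bd{a(w)}+\Err$.
\end{lemma}

\begin{proof}
Call $v\notin X$ \emph{stiff} if $a(v)=0$, and \emph{loose} otherwise. Call a neighbor of $v$ \emph{unique for $v$} if it lies outside $X$ and no other neighbor of $v$ has its color. The neighbors of $v$ outside $X$ use exactly $k-3-a(v)$ colors. Hence
\begin{equation}\label{eq:excess}
|N(v)\cap X|+\sum_{c\notin\alpha}\bigl(|N(v)\cap\eta^{-1}(c)|-1\bigr)_+\le a(v)+2 .
\end{equation}
Let $r(w)$ be the number of colors used by the stiff neighbors of $w$.

\medskip
\noindent\textbf{Step 1: loose neighbors.}
Resample the colors on $N(w)\setminus X$, keeping them outside $\alpha$. Since $N(w)$ is independent, the classes are product sets, and the stiff neighbors and their colors are constant on each class. There are $m=k-3-r(w)$ colors outside $\alpha$ that are used neither by $w$ nor by a stiff neighbor. As $w$ has a neighbor in $X$, it has at most $m+1$ loose neighbors. A loose neighbor $x$ receives color $c$ with probability $q_x(c)\le1/2$. If $m\ge1$, then summing over these $m$ colors and using convexity shows that the class average of $a(w)$ is
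\[
\sum_c\prod_x\bigl(1-q_x(c)\bigr)\ge\sum_c4^{-\sum_xq_x(c)}\ge m\,4^{-(m+1)/m}\ge\frac m{16}.
\]
The bound $m/16$ also holds when $m=0$. Corollary~\ref{cor:resample}, applied to $\one\{T\text{ wide}\}\,a(w)/k$, gives
\begin{equation}\label{eq:loose}
\bd{k-3-r(w)}\le64\bd{a(w)}+\Err .
\end{equation}

\medskip
\noindent\textbf{Step 2: moves for stiff neighbors.}
Consider the pairs $(x,y)$ in which $x$ is stiff and unique for $w$, and $y\ne w$ is unique for $x$. By \eqref{eq:excess} at $w$ and at $x$, there are at least $(r(w)-a(w)-2)(k-6)$ such pairs. Let $d=\eta(x)$. Form $\eta'$ by giving $x$ the color $\eta(y)$ and changing $y$ by the first rule that applies.
\begin{enumerate}
\item If $y$ is loose, give it the least color in $A(y)$.
\item If $x$ is unique for $y$, give $y$ the color $d$.
\item If $y$ has no neighbor in $T$, give it the symbol $*$.
\end{enumerate}
If no rule applies, call the pair \emph{bad}.

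In case (3), $y$ is stiff and sees $d$ at least twice, so it has at most one neighbor in $X$ by \eqref{eq:excess}. Thus in each case $\eta'$ is a pattern, $\eta\to\eta'$, and $T$ is still a component. By (W3), $\omega(S',T)\ge\omega(S,T)$.

Fix $\eta'$, $S'$, $T$ and $uw$. We count the ways in which they can arise. There are at most $k$ choices for $x$. Since $G$ has no triangle, $y\notin N(w)$, so $d$ belongs to $A(w)$ as computed in $\eta'$. In $\eta'$ we also have $a(x)\le1$, so by \eqref{eq:excess} at most six neighbors of $x$ are not unique for $x$. In cases (1) and (3), $y$ is one of them. Indeed, in case (1) its new color already appeared next to the stiff vertex $x$. In case (2), $y$ is the only neighbor of $x$ with color $d$. This leaves at most seven choices for $y$, after which $\eta$ and $S$ are determined.

We have $F(\eta,S)^2\le2F(\eta',S')^2+2(F(\eta,S)-F(\eta',S'))_+^2$. So (W1) and Lemma~\ref{lem:stable} give
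\[
\bd{\#\{\text{pairs that are not bad}\}}\le14k\bd{a(w)}+\Err .
\]

\medskip
\noindent\textbf{Step 3: bad pairs.}
If $w$ has more than $k/100$ neighbors in $T$, then $a(w)+2>k/100$ by \eqref{eq:excess}. The number of bad pairs for $w$ is then at most $k^2\le100k(a(w)+2)$.

For the other $w$, we count quadruples $(u,w,x,y)$ starting from $y$. There are at most $|\partial T|$ choices for $y$, since it has a neighbor in $T$. As $y$ is stiff, \eqref{eq:excess} shows that exactly one color is repeated on $N(y)$, and that it appears exactly twice. This leaves two choices for $x$, at most $k$ for $w$, and at most $k/100$ for $u$. These pairs therefore add at most $k^2/50$ to the average over $\partial T$.

\medskip
Steps 2 and 3 together give
\[
(k-6)\bd{r(w)-a(w)-2}\le114k\bd{a(w)}+\bigl(k^2/50+200k\bigr)\bd1+\Err .
\]
Since $k-6\ge k/2$, it follows that $\bd{r(w)}\le229\bd{a(w)}+(k/25+402)\bd1+\Err$. Adding \eqref{eq:loose} gives $(24k/25-405)\bd1\le293\bd{a(w)}+\Err$. For $k\ge1000$, the coefficient on the left is at least $k/2$.
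\end{proof}

\subsection{From available colors to fluctuations}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
For distinct $c,d\notin\alpha$, let $W_{cd}$ be the set of vertices colored $c$ or $d$ that have no neighbor colored $c$ or $d$. Let $e_{cd}$ be the number of edges between $T$ and $W_{cd}$, and put
\[
g_{cd}=\min\bigl\{1,\ |T|^{-1/2}|\delta_c(T)-\delta_d(T)|\bigr\}.
\]
By \eqref{eq:meandeficit}, $\avg_c\delta_c(T)_-\le\avg_c\delta_c(T)_+$. Also $\delta_c(T)\le2|T|$. These facts imply
\begin{equation}\label{eq:phi}
\avg_{\{c,d\}}g_{cd}\le4\varphi,\qquad |T|^{-1}\avg_c\delta_c(T)_-\le2\varphi .
\end{equation}

Resample the vertices of $W_{cd}$ independently from $\{c,d\}$. This leaves $W_{cd}$ unchanged. The difference $\delta_c(T)-\delta_d(T)$ is then a constant plus $Y=\sum_{w\in W_{cd}}\pm|N(w)\cap T|$, with independent uniform signs. We have $\E Y^2\ge e_{cd}$ and $\E Y^4\le3(\E Y^2)^2$. By the Paley--Zygmund inequality and symmetry, each of the events $\pm Y\ge\frac12\sqrt{e_{cd}}$ has probability at least $3/32$. Hence
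\[
\bar g_{cd}\ge\tfrac3{64}\min\{1,e_{cd}/|T|\}.
\]
Moreover, $e_{cd}\le|\partial_cT|+|\partial_dT|\le4|T|+\delta_c(T)_-+\delta_d(T)_-$. It follows that
\[
\frac{e_{cd}}{|T|}\le\frac{256}3\,\bar g_{cd}+\frac{\delta_c(T)_-+\delta_d(T)_-}{|T|}.
\]
By Corollary~\ref{cor:resample} and \eqref{eq:phi}, we get $\wt{\avg_{\{c,d\}}e_{cd}/|T|}\le O(1)\wt\varphi+\Err$.

On the other hand, $\sum_{\{c,d\}}e_{cd}=\sum_{uw\in\partial T}a(w)$. For wide $T$ this gives
\[
\avg_{\{c,d\}}\frac{e_{cd}}{|T|}\ge\frac1k\avg_{uw\in\partial T}a(w).
\]
Lemma~\ref{lem:avail} now yields $\bd1\le O(1)\wt\varphi+\Err$. If $T$ is not wide, then $\avg_c\delta_c(T)\ge|T|/2+1\ge\sqrt{|T|}$, and so $\varphi=1$. Thus $\wt1\le\bd1+\wt\varphi$, which completes the proof.
\end{proof}

\section{Removing the Swaps}\label{sec:remove}

\subsection{A constrained chain on a product space}

Let $\mc S=\mc S_1\times\dots\times\mc S_m$, where $|\mc S_i|\le N$ for all $i$ and $N\ge16$. Suppose that each $\mc S_i$ has a nonempty set of \emph{good} values. Let $\mc S^+$ be the set of points with at least one good coordinate. Call a pair $(\xi,\xi')$ \emph{legal} if the two points agree outside a set of one or two consecutive indices, and each has a good coordinate in that set. Put
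\[
\mc D(f)=\frac1{|\mc S|}\sum_{(\xi,\xi')\text{ legal}}\bigl(f(\xi)-f(\xi')\bigr)^2 .
\]

\begin{lemma}\label{lem:kcm}
For every $f:\mc S\to\mathbb R$ there is a constant $c$ with $\|\one_{\mc S^+}(f-c)\|^2\le N^{O(1)}\mc D(f)$.
\end{lemma}

\begin{proof}
Let $\ell=N^2$ and $\varepsilon=e^{-N}$, so that $(\ell+1)\varepsilon\le1/4$. For $i\ge\ell+2$, let $W_i=\{i-\ell,\dots,i-1\}$, and let $\mc B_i$ be the event that no coordinate in $W_i$ is good. Its probability is at most $\varepsilon$. For $i\le\ell+1$, let $\mc B_i$ be empty. Write $\E_W$ for averaging over the coordinates in $W$, and put $\nabla_i=I-\E_{\{i\}}$.

\medskip
\noindent\textbf{Step 1: transporting a good value.}
Fix a good value at each index. Let $\xi^i$ be $\xi$ with coordinate $i$ set to that value. If $\xi_j$ is good, then $\xi,\xi^j,\xi^{j\pm1},\dots,\xi^i$ is a path of legal pairs. When $|i-j|\le\ell$, it has at most $\ell+1$ steps, and each step between distinct points is used by $N^{O(1)}$ triples $(\xi,i,j)$. Hence
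\begin{equation}\label{eq:transport}
\sum_{|i-j|\le\ell}\E\bigl[\one\{\xi_j\text{ good}\}\,(f(\xi)-f(\xi^i))^2\bigr]\le N^{O(1)}\mc D(f).
\end{equation}
Let $\mc G_i$ be the event that some coordinate $j$ with $0<|i-j|\le\ell$ is good. Neither $\mc G_i$ nor $f(\xi^i)$ depends on $\xi_i$. So \eqref{eq:transport} implies
\begin{equation}\label{eq:single}
\sum_i\|\one_{\mc G_i}\nabla_if\|^2\le N^{O(1)}\mc D(f).
\end{equation}

\medskip
\noindent\textbf{Step 2: a good first coordinate.}
Let $h(\xi)=f(\xi^1)$. Then $\nabla_1h=0$. For $i\ge2$ we have $\nabla_ih(\xi)=(\nabla_if)(\xi^1)$, and $\xi^1\in\mc G_i$ whenever $\xi\notin\mc B_i$. The map $\xi\mapsto\xi^1$ is at most $N$-to-one. So \eqref{eq:single} gives $\sum_i\|\one_{\mc B_i^c}\nabla_ih\|^2\le N^{O(1)}\mc D(f)$.

The martingale differences $d_i=\E_{<i}\nabla_ih$ are orthogonal, and $\Var h=\sum_i\|d_i\|^2$. For $i\ge\ell+2$, Cauchy--Schwarz in the coordinates of $W_i$ gives
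\[
\|\E_{<i}(\one_{\mc B_i}\nabla_ih)\|^2\le\varepsilon\|\nabla_i\E_{<i-\ell}h\|^2
=\varepsilon\|\nabla_i(d_{i-\ell}+\dots+d_i)\|^2\le\varepsilon\sum_{j=i-\ell}^i\|d_j\|^2 .
\]
Splitting each $d_i$ according to $\mc B_i$, we get $\Var h\le N^{O(1)}\mc D(f)+2\varepsilon(\ell+1)\Var h$. Thus $\Var h\le N^{O(1)}\mc D(f)$.

\medskip
\noindent\textbf{Step 3: the position of the first good coordinate.}
Let $g=\one_{\mc S^+}(f-\E h)$. Let $\mc A_j$ be the event that the first good coordinate is $j$. By Step 2 and by \eqref{eq:transport} with $i=1$,
\[
\sum_{j\le\ell+1}\|\one_{\mc A_j}g\|^2\le N^{O(1)}\mc D(f).
\]
For $j\ge\ell+2$, let $\mc A_j'$ be the event that coordinate $j$ is good and no coordinate before $j-\ell$ is good. This event does not depend on the coordinates in $W_j$, and $\mc A_j=\mc A_j'\cap\mc B_j$. By the Efron--Stein inequality on $W_j$,
\begin{align*}
\|\one_{\mc A_j}g\|^2&\le2\|\one_{\mc A_j'}(g-\E_{W_j}g)\|^2+2\|\one_{\mc A_j}\E_{W_j}g\|^2\\
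&\le2\sum_{i\in W_j}\|\one_{\mc G_i}\nabla_if\|^2+2\varepsilon\|\one_{\mc A_j'}g\|^2 .
\end{align*}
A point lies in at most $\ell+1$ of the events $\mc A_j'$. Summing over $j$ and using \eqref{eq:single} gives $\|g\|^2\le N^{O(1)}\mc D(f)+\frac12\|g\|^2$.
\end{proof}

\subsection{Nets of edges}

Call a set of edges \emph{separated} if any two of them are at distance at least $4$ in $G$. By greedy coloring, $E$ can be partitioned into separated sets $M_1,\dots,M_r$ with $r=k^{O(1)}$. For an edge $e$, let $P_e$ be conditional expectation given the colors outside the ends of $e$. These projections commute for edges at distance at least $2$. The product $\Pi_i=\prod_{e\in M_i}P_e$ is conditional expectation given the colors outside the vertices of $M_i$.

\begin{lemma}\label{lem:detect}
Under the hypothesis of Theorem~\ref{thm:reduction}, $\Var f\le k^{O(1)}\tau\sum_{i=1}^r\|f-\Pi_if\|^2$.
\end{lemma}

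\begin{proof}
Put $f_0=f$, $f_i=\Pi_if_{i-1}$, $g=f_r$ and $\beta=\sum_i\|f-\Pi_if\|$. Since $\|f-f_i\|\le\|f-\Pi_if\|+\|f-f_{i-1}\|$, we have $\|f-f_i\|\le\beta$ for all $i$. List the edges as $e_1,e_2,\dots$, one class after another, and put $g_0=f$ and $g_j=P_{e_j}g_{j-1}$. By Pythagoras,
\[
\sum_j\|g_j-g_{j-1}\|^2=\|f\|^2-\|g\|^2=\sum_i\|f_i-f_{i-1}\|^2\le4r\beta^2 .
\]
Fix $e$ and follow the quantity $\|(I-P_e)g_j\|$. It vanishes at the step where $e_j=e$. At a later step it does not increase if $P_{e_j}$ commutes with $P_e$. Otherwise it increases by at most $\|g_j-g_{j-1}\|$. Each projection fails to commute with at most $2k^2$ others. So Cauchy--Schwarz gives
\[
\sum_e\|g-P_eg\|^2\le(2k^2)^2\cdot4r\beta^2 .
\]
Every recoloring or swap takes place within an edge, and an edge has at most $k^2$ colorings. Hence $\cE_2(g)\le2k^2\sum_e\|g-P_eg\|^2$. The lemma now follows from $\Var f\le2\beta^2+2\Var g\le2\beta^2+2\tau\cE_2(g)$.
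\end{proof}

Call a vertex set \emph{thawed} in a coloring if it contains an unfrozen vertex.

\begin{lemma}\label{lem:block}
Every edge $e$ lies in a connected set $B_e$ of at most four vertices, all within distance $1$ of $e$, with the following property. Every $\sigma\in\Omega$ agrees outside $B_e$ with a coloring in which $B_e$ is thawed.
\end{lemma}

\begin{proof}
Let $u$ be an end of $e$. If $\deg u<k-1$, then $u$ is never frozen, and we take $B_e=e$. Otherwise $u$ has two nonadjacent neighbors $x$ and $y$, because $G$ is connected and is not $K_k$. Take $B_e=e\cup\{x,y\}$. If $B_e$ is not already thawed, then $x$ and $u$ are frozen, so their colors can be swapped. Before the swap, $u$ was the only neighbor of the frozen vertex $y$ with color $\sigma(u)$. After it, that color is available at $y$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
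Let $f:\Omega^+\to\mathbb R$. We first extend $f$ to $\Omega$. Fix an edge $e_0$. For frozen $\sigma$, let $\sigma^*$ be obtained by thawing $B_{e_0}$ as in Lemma~\ref{lem:block}. For $\sigma\in\Omega^+$, let $\sigma^*=\sigma$. Set $f(\sigma)=f(\sigma^*)$. Frozen colorings admit no recolorings, so $\cE_1(f)$ depends only on the original function.

Fix $i$. We claim that
\begin{equation}\label{eq:claim}
\|f-\Pi_if\|^2\le k^{O(1)}\cE_1(f).
\end{equation}
Extend $M_i$ to a maximal separated set $M$, and call the sets $B_e$ with $e\in M$ \emph{blocks}. Distinct blocks are disjoint and nonadjacent. Every vertex is within distance $4$ of an edge of $M$. So joining two edges of $M$ whenever their distance is at most $9$ gives a connected graph. The cube of a connected graph has a Hamiltonian path~\cite{Sek}. We may therefore order the blocks so that consecutive ones are at distance $O(1)$ in $G$.

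Condition on the colors outside the blocks. The remaining colorings form a product space whose factors have size at most $N=k^4$. Whether a block is thawed depends only on its own coordinate, and we call the thawed values good. Each factor has a good value by Lemma~\ref{lem:block}. Every legal pair lies in $R_b^+$ for an absolute constant $b$, since two consecutive blocks can be joined by a path of bounded length.

Let $\mc U$ be the set of colorings with a thawed block. Apply Lemma~\ref{lem:kcm} under each conditioning, and then Corollary~\ref{cor:route}. This gives a function $c$ of the colors outside the blocks such that
\begin{equation}\label{eq:onU}
\|\one_{\mc U}(f-c)\|^2\le k^{O(1)}\cE_{R_b^+}(f)\le k^{O(1)}\cE_1(f).
\end{equation}

Now let $\sigma\notin\mc U$. Choose an unfrozen vertex $z$ of $\sigma^*$, taking $z\in B_{e_0}$ if $\sigma$ is frozen. Obtain $\sigma'\in\mc U$ from $\sigma$ by thawing a block within distance $4$ of $z$. Then $c(\sigma')=c(\sigma)$. After enlarging the constant $b$, we also have $(\sigma^*,\sigma')\in R_b^+$. The coloring $\sigma'$ has exactly one thawed block, so it arises from at most $k^4$ colorings $\sigma$. Writing
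\[
f(\sigma)-c(\sigma)=\bigl(f(\sigma^*)-f(\sigma')\bigr)+\bigl(f(\sigma')-c(\sigma')\bigr),
\]
we obtain
\[
\|\one_{\Omega\setminus\mc U}(f-c)\|^2\le2k^4\cE_{R_b^+}(f)+2k^4\|\one_{\mc U}(f-c)\|^2 .
\]
The function $c$ does not depend on the colors of the vertices of $M_i$, so $\|f-\Pi_if\|\le\|f-c\|$. Together with \eqref{eq:onU}, this proves \eqref{eq:claim}.

By Lemma~\ref{lem:detect}, $\Var f\le k^{O(1)}\tau\cE_1(f)$. Let $\pi$ be uniform on $\Omega^+$, and let $P$ be the transition matrix of the Glauber dynamics. Each recoloring has probability $1/(nk)$. Therefore
\[
\Var_\pi f\le\frac{|\Omega|}{|\Omega^+|}\Var f\le k^{O(1)}\tau\,\frac{|\Omega|}{|\Omega^+|}\cE_1(f)
=k^{O(1)}\tau\cdot2nk\,\langle f,(I-P)f\rangle_\pi .\qedhere
\]
\end{proof}

\section{Fast Mixing: Proof of Theorem~\ref{thm:main}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:swap} and~\ref{thm:reduction} give the bounds on $\Trel$. If a vertex has $j$ admissible colors given the rest of the coloring, then its Metropolis update has eigenvalues in $\{1,1-j/k\}$. So $P$ is positive semidefinite. The standard spectral bound then gives $\Tmix\le\lceil\Trel\log(4|\Omega^+|)\rceil$, and $|\Omega^+|\le k^n$.
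\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $f$ be the indicator that a given vertex has color $1$. By symmetry of the colors, $\Var_\pi f=\frac1k(1-\frac1k)$, while $\langle f,(I-P)f\rangle_\pi\le\frac1{nk}(1-\frac1k)$. Hence $\Trel\ge n$.

For the two constructions, let $J$ be a finite connected cover of $K_k$ with girth at least $g$. Such covers exist because free groups are residually finite. The graph $J$ is $(k-1)$-regular, and the covering map is a frozen $k$-coloring. Fix an edge $xy$ that lies on a cycle of $J$.

(1) Let $k=\Delta+1$. Take $m=2j-1$ copies of $J-xy$, and add the edges $y_ix_{i+1}$ for $i<m$. Start the dynamics from the coloring given by the covering map on every copy. Only $x_1$ and $y_m$ are unfrozen, and any other vertex can change only after one of its neighbors has changed. The added edges are bridges. So before $x_j$ can change, the chain must select $x_1,\dots,x_j$ in this order, or $y_m,\dots,y_j$ in this order. Within $t\le jn/(8e)$ steps, this has probability at most
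\[
2\binom tjn^{-j}\le2\Bigl(\frac{et}{jn}\Bigr)^j\le\frac14 .
\]
Under $\pi$, the vertex $x_j$ has its initial color with probability $1/k\le1/4$. The distance from stationarity at time $t$ is thus at least $1/2$. Since $j\ge n/(2|J|)$, the claim follows.

(2) Let $k=\Delta$. Take $m$ copies of $J$ itself, and add the edges $y_ix_{i+1}$ for $i<m$. For each copy, record its coloring if that is a frozen coloring of $J$, and record a blank otherwise. A recoloring can neither leave nor enter a frozen coloring of $J$. So the list of records is constant on each communicating class.

Let $\theta>0$ be the fraction of colorings of $J$ that are frozen. Expose a uniform coloring one copy at a time. By symmetry of the colors, each copy is uniform subject to at most one forbidden color at $x_i$. Its record is therefore blank with conditional probability $1-\theta$, and takes any other given value with conditional probability at most $\theta/2$. Hence every class has probability at most $(1-\theta/2)^m$.
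\end{proof}

\appendix

\section{Deferred Computation: Proof of Lemma~\ref{lem:life}}\label{app}

We drop the argument $s$ where it is clear, and primes denote derivatives in $s$. Thus $m_i'=-\delta_i$ and $z_i'=p\,\delta_iz_i/m_i$.

Two of the functions $z_i$ meet at most once, because the equation $z_i=z_j$ reduces to a linear equation in $s$ that fails at $s=0$. Two of the functions $m_i$ either meet at most once or coincide, and in the latter case they have the same $\delta_i$. Cut $[0,1]$ at all the isolated meeting times.

The function $\Psi$ is continuous. The function $D$ can only jump upward, for the following reason. Fix a time $s_0$ and a level $u$ different from all $z_i(s_0)$. The set of indices with $z_i>u$ is constant near $s_0$. Among those tied for least mass at $s_0$, one with the smallest $\delta_i$ is selected just before $s_0$, and one with the largest $\delta_i$ just after. Hence $D(s_0-)\le D(s_0)\le D(s_0+)$, with the corresponding one-sided statements at $0$ and $1$.

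\medskip
\noindent\textbf{Step 1: the derivatives.}
Work on one open interval of the subdivision. Discard each index for which another index has no larger mass and a larger value of $z$. Number the remaining indices so that $m_1<\dots<m_r$ and $z_1<\dots<z_r$. Put $z_0=0$ and $m_{r+1}=\infty$, and define
\[
\psi_i=\frac{z_i-z_{i-1}}{m_i^2},\qquad
\theta_i=z_i\Bigl(\frac1{m_i^2}-\frac1{m_{i+1}^2}\Bigr),\qquad
\lambda_i=2\psi_i+p\,\theta_i,\qquad
Q=\sum_i\frac{\lambda_i\delta_i^2}{m_i}.
\]
Then $\Psi=\sum_i\psi_i=\sum_i\theta_i$ and $D=\sum_i\delta_i\psi_i$. Also
\begin{equation}\label{eq:psiprime}
\sum_i\lambda_i=(p+2)\Psi,\qquad \Psi'=\sum_i\frac{\lambda_i\delta_i}{m_i}.
\end{equation}
With $\zeta_i=\delta_i^2z_i/m_i^3$, we have
\[
D'=2\sum_i\frac{\psi_i\delta_i^2}{m_i}+p\sum_i\zeta_i-p\sum_{i\ge2}\frac{\delta_i\delta_{i-1}z_{i-1}}{m_i^2m_{i-1}} .
\]
Since $z_{i-1}\le z_i$, the $i$th term of the last sum is at most
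\[
\sqrt{\zeta_i\zeta_{i-1}\frac{m_{i-1}}{m_i}}\le\frac12\Bigl(\zeta_i+\zeta_{i-1}\frac{m_{i-1}}{m_i}\Bigr).
\]
Moreover, $\zeta_i(1-m_i/m_{i+1})\ge\frac12\zeta_i(1-m_i^2/m_{i+1}^2)=\frac12\theta_i\delta_i^2/m_i$. Therefore
\[
D'\ge\sum_i\Bigl(2\psi_i+\frac p4\theta_i\Bigr)\frac{\delta_i^2}{m_i}\ge\frac Q4 .
\]
Put $\mc I=\int_0^1Q\,ds$. As all jumps are upward, $D(1)-D(0)\ge\mc I/4$.

\medskip
\noindent\textbf{Step 2: the total weight.}
By \eqref{eq:psiprime}, Cauchy--Schwarz and the bound $m_i\ge100(p+2)$, we have $|\Psi'|\le\sqrt{Q\Psi}/10$. Hence $\sqrt{\Psi(s)}\le\sqrt{\Psi(0)}+\sqrt{\mc I}/20$, and so
\begin{equation}\label{eq:psibound}
\Psi(s)\le2\Psi(0)+\mc I/200\qquad(0\le s\le1).
\end{equation}
It follows that
\begin{equation}\label{eq:Ibound}
D(1)-D(0)-5\Psi(1)\ge\mc I/5-10\Psi(0).
\end{equation}

\medskip
\noindent\textbf{Step 3: the area swept out.}
Consider the staircase region $\{(t,u):0<u<M_s(t)\}$ under the measure $t^{-5/2}\,dt\,du$. It varies continuously with $s$. Its vertical side at $t=m_i$ moves at speed $|\delta_i|$, and its horizontal side at $u=z_i$ moves at speed $p|\delta_i|z_i/m_i$. So it sweeps out measure at rate at most
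\[
\sum_i|\delta_i|\Bigl(\frac{z_i-z_{i-1}}{m_i^{5/2}}+\frac{pz_i}{m_i}\bigl(m_i^{-3/2}-m_{i+1}^{-3/2}\bigr)\Bigr)
\le\sum_i\frac{\lambda_i|\delta_i|}{\sqrt{m_i}}\le\sqrt{(p+2)Q\Psi}.
\]
Integrating over $s$ and using \eqref{eq:psibound}, we obtain
\begin{equation}\label{eq:area}
\int_0^\infty\bigl(M_1(t)-M_0(t)\bigr)_+\frac{dt}{t^{5/2}}\le\sqrt{p+2}\,\bigl(\mc I+\Psi(0)\bigr).
\end{equation}

Return to the original indices, and let $j=j(t)$ and $m_j=m_j(0)$. If $\delta_j>0$, then $m_j(1)\le m_j\le t$. Hence
\[
M_1(t)\ge z_j(1)=M_0(t)\,(1-\delta_j/m_j)^{-p}\ge M_0(t)\,(1+p\,\delta_j/m_j).
\]
Since $t^{-5/2}\ge\sqrt{m_j}\,t^{-3}$, the left side of \eqref{eq:area} is at least $p$ times the integral in Lemma~\ref{lem:life}. Finally, $p/\sqrt{p+2}\ge\sqrt p/2$. So the left side of the lemma is at most $2(\mc I+\Psi(0))$, and \eqref{eq:Ibound} completes the proof. \qed

\end{document}
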